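# The sharp Hölder exponent for pathwise uniqueness of the heat equation with one-sided stable noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the stochastic heat equation on $\mathbb R^d$ driven by spectrally positive $\alpha$-stable white noise, with a nondecreasing $\gamma$-Hölder noise coefficient. We prove pathwise uniqueness for $\gamma\ge\gamma_c=(1+d/2)(1-1/\alpha)$. For every $\gamma<\gamma_c$ we show that it fails, even among nonnegative solutions, for the coefficient $X^\gamma$ with constant immigration. For super-Brownian motion with $\alpha$-stable branching and no immigration, we prove uniqueness strictly beyond this threshold. In dimension one this covers $1<\alpha\le 9/5$, where the previously known range was $1<\alpha<\sqrt5-1$.

## 1. Introduction

Fix $d\ge1$, $1<\alpha<\min(2,1+2/d)$ and $0<\gamma<1$. Put
$$\beta=\alpha-1,\qquad a=\frac{d\beta}2<1,\qquad \rho=\alpha\gamma,\qquad \kappa=\frac{1-a}{\alpha-\rho},\qquad \gamma_c=\Big(1+\frac d2\Big)\Big(1-\frac1\alpha\Big)<1 .$$
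Note that $\gamma\ge\gamma_c$ if and only if $\kappa\ge1$.

Let $N$ be an $(\mathcal F_t)$-Poisson measure on $(0,\infty)\times\mathbb R^d\times(0,\infty)$ with intensity $dt\,dx\,\nu(dr)$, where $\nu(dr)=\frac{\alpha\beta}{\Gamma(2-\alpha)}r^{-1-\alpha}dr$. The stable noise is $L(dt,dx)=\int r\,\widetilde N(dt,dx,dr)$. We study
$$\partial_tX=\tfrac12\Delta X+b(X)+\sigma(X)\dot L \tag{1}$$
and its main special case
$$\partial_tX=\tfrac12\Delta X+\theta+X^\gamma\dot L,\qquad X\ge0,\quad\theta\ge0. \tag{2}$$

### Previous results

Mytnik [My] constructed weak solutions of (2) with $\theta=0$ and left their uniqueness as an open problem. For $\gamma=1/\alpha$ the solution is the density of super-Brownian motion with $(1+\beta)$-stable branching, which is unique in law.

The best pathwise result I know of is due to Yang and Zhou [YZ]. It treats nondecreasing $\gamma$-Hölder $\sigma$ when
$$d=1,\qquad \frac{2(\alpha-1)}{(2-\alpha)^2}<\gamma<\frac1\alpha+\frac{\alpha-1}2 .$$
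It allows some non-Lipschitz drifts, and needs an extra integrability assumption when $\alpha\gamma>1$. The range forces $\alpha<3-\sqrt3$, and for super-Brownian motion it is $\alpha<\sqrt5-1$.

Maitra [Ma] proved uniqueness in law for $d=1$, $\theta=0$, $1/\alpha<\gamma<1$. Wang, Yan and Zhou [WYZ] proved a comparison theorem for Lipschitz coefficients. I know of no earlier pathwise uniqueness result for (2) with $d\ge2$, and no earlier nonuniqueness result for (2).

For Gaussian white noise in $d=1$ the threshold is $3/4$. Uniqueness above it is due to Mytnik and Perkins [MP], nonuniqueness below it to Mueller, Mytnik and Perkins [MMP1], and uniqueness at $3/4$ to Li, Xiong and Yang [LXY]. Nonuniqueness among nonnegative solutions is known with immigration for $\gamma\le1/2$ [BMP, C], and without immigration for $\gamma=1/2$ [LS].

### Solutions

Let $p_t$ and $P_t$ be the kernel and semigroup of $\frac12\Delta$. For a predictable field $H$ and a starting time $t_0$ (zero unless stated otherwise), write
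$$(H\star L)_t(x)=\int_{(t_0,t)\times\mathbb R^d}p_{t-s}(x-z)H_s(z)\,L(ds,dz).$$
Let $w$ be the probability density proportional to $e^{-|x|}$. Since $\Delta w\le w$ in distributions, $P_tw\le e^{t/2}w$. Put $\mathbf P=P\otimes w(x)dx$, with expectation $\mathbf E$ and $L^q$ norm $\|\cdot\|_q$. We write $\mu(\phi)=\int\phi\,d\mu$, and similarly for densities.

Let $\mu$ be a signed measure with $|\mu|(w)<\infty$. A *solution* of (1) started from $\mu$ is a predictable field $X$ such that
$$\sup_{0<t\le T}t^a\,\mathbf E|X_t|^q<\infty\qquad(T<\infty,\ 1\le q<\alpha) \tag{3}$$
and, for each $t>0$, $\mathbf P$-a.e.,
$$X_t=P_t\mu+\int_0^tP_{t-s}b(X_s)\,ds+(\sigma(X)\star L)_t .$$

This class contains the usual weak solutions of (2) with $\theta=0$, which we call *finite-mass solutions* [Hu, Definition 1.1]. These are nonnegative predictable densities of càdlàg finite-measure-valued processes, with $\int_0^t\!\int X^\rho<\infty$ a.s., that satisfy (2) against Schwartz functions. They exist for every finite $\mu\ge0$ [My, Hu]. By [Hu, Theorem 1.4], each has a version satisfying the mild equation and
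$$EX_t(x)^q\le Ct^{-a}(1+P_t\mu(x))+C(P_t\mu(x))^q\qquad(t\le T,\ 1\le q<\alpha),$$
which implies (3). The use of $\Delta$ in place of $\frac12\Delta$ in [Hu] is only a rescaling.

### New results

**Theorem 1.** *Let $\gamma\ge\gamma_c$. Let $b$ be Lipschitz, and let $\sigma$ be nondecreasing with $|\sigma(v)-\sigma(v')|\le c_\sigma|v-v'|^\gamma$. If $X,Y$ solve (1) with the same noise, started from $\mu,\mu'$, then*
$$\mathbf E|X_t-Y_t|\le e^{(1/2+\mathrm{Lip}\,b)t}\,|\mu-\mu'|(w).$$
*In particular, pathwise uniqueness holds.*

**Theorem 2.** *Let $\gamma<\gamma_c$ and $\theta>0$. There are two nonnegative solutions $X,Y$ of (2), with the same noise and zero initial data, and a time $T>0$, such that $E|X_T(x)-Y_T(x)|\ge\theta T$ for all $x$.*

So $\gamma_c$ is the exact threshold, for every admissible $\alpha$ and $d$. In particular, stable super-Brownian motion with constant immigration is pathwise unique if and only if $\beta\le2/(d+2)$.

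Without immigration, uniqueness extends further. Let $\gamma=1/\alpha$, so that $\kappa=1/\beta-d/2$. Let $t^{-1/\beta}F(x/\sqrt t)$ be the very singular solution of $\partial_tV=\frac12\Delta V-V^\alpha$ (see §5), and define
$$\lambda_0=\inf\Big\{\int\big(\tfrac12|\nabla g|^2+\alpha F^\beta g^2\big)p_1\,dy:\ g\in C_c^\infty,\ \int g^2p_1\,dy=1\Big\}.$$

**Theorem 3.** *Let $\gamma=1/\alpha$ and $\theta=0$. If $\lambda_0>1$, finite-mass solutions of (2) are pathwise unique for every finite initial measure. Moreover,*
$$\lambda_0\ge\alpha\kappa\Big(1-\frac{2\beta^2\kappa}{4-(d-1)\beta}\Big). \tag{4}$$
*Hence, in every dimension, uniqueness holds on an interval of $\beta$ extending strictly past $2/(d+2)$. For $d=1$ it holds for all $1<\alpha\le9/5$.*

Thus for $d=1$ and $5/3<\alpha\le9/5$, super-Brownian motion is pathwise unique, but any positive constant immigration destroys uniqueness.

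By the Yamada–Watanabe principle [Ku], Theorems 1 and 3 also give strong existence and uniqueness in law for finite-mass solutions in their ranges. I do not decide the cases with $\theta=0$ and $\gamma<\gamma_c$ that lie outside Theorem 3.

### Method and credit

Our truncation of the noise is a classical device, also used when Chen and Hong [CH] analyse the local time of stable super-Brownian motion. They truncate the jump sizes, so that the martingale term becomes a sum of positive atoms minus an absolutely continuous compensator. They read off a one-sided property path by path, and then remove the truncation by martingale estimates.

We apply truncation to the difference of two solutions. It lets us split the difference into two nonnegative fields with no common jumps, plus a remainder. Smallness of the remainder gives uniqueness. The absence of common jumps is what keeps the two solutions apart in Theorem 2.

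Three ideas are borrowed from other papers. Comparing with an auxiliary process on short intervals and summing the errors is the scheme of [LXY], whose Gaussian proof uses a linear equation and second moments that are infinite here. Interlaced immigration appears in [C]. The Gaussian counterpart of $\lambda_0$ was introduced in [MMP2] and used for nonuniqueness in [LS].

Throughout, $q\in(\max(1,\rho),\alpha)$, and constants may depend on a fixed time horizon.

## 2. The truncated noise

Write $L=L^\varepsilon+L_\varepsilon$, where $L^\varepsilon$ contains the compensated jumps of size $r>\varepsilon$. Then
$$L^\varepsilon=\Lambda-c_\varepsilon\,dt\,dx,\qquad \Lambda=\int_{r>\varepsilon}r\,N(\cdot,\cdot,dr)\ge0,\qquad c_\varepsilon=\int_\varepsilon^\infty r\,\nu(dr).$$
Limits $\varepsilon\to0$ are taken along a sequence.

**Lemma 4.** *Let $L'\in\{L,L^\varepsilon,L_\varepsilon\}$. For predictable $G$ and $v>0$,*
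$$P\Big(\Big|\int G\,dL'\Big|>v\Big)\le Cv^{-\alpha}E\iint|G|^\alpha. \tag{5}$$
*If $\Theta_H(t):=\int_{t_0}^t(t-s)^{-a}\,\mathbf E|H_s|^\alpha ds$ is finite, then*
$$\mathbf P(|(H\star L')_t|>v)\le Cv^{-\alpha}\Theta_H(t),\qquad \|(H\star L')_t\|_q^\alpha\le C\Theta_H(t), \tag{6}$$
*and $\|(H\star L_\varepsilon)_t\|_q\to0$ as $\varepsilon\to0$. The constants do not depend on $\varepsilon$.*

*Proof.* Let $S$ be the set of jump sizes in $L'$. Split the integral according to whether $r|G|\le v$. Estimate the first part in $L^2$ and the second in $L^1$. The probability in (5) is then at most
$$CE\iint\!\int_S\min\big(r^2G^2/v^2,\ r|G|/v\big)\,\nu(dr)\,dz\,ds. \tag{7}$$
Integrating in $r$ gives (5).

Since $p_t^\alpha\le Ct^{-a}p_t$ and $P_tw\le Cw$, the first bound in (6) follows. The second follows by integrating the tail. For $S=(0,\varepsilon]$, dominated convergence in (7) gives convergence in $\mathbf P$-measure. The uniform tail bound upgrades this to $L^q$. ∎

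The proof works for any probability weight that satisfies $P_rw\le Cw$ for $r\le t-t_0$. It also works conditionally on any $\mathcal G\subset\mathcal F_{t_0}$, because $G$ may be multiplied by the indicator of an event in $\mathcal G$.

The mild equation can be restarted at any deterministic time. For $L^\varepsilon$ this is the ordinary Fubini theorem, and Lemma 4 lets $\varepsilon\to0$.

**Lemma 5.** *Let $f(s,z,v)$ be predictable. Suppose that in $v\ge0$ it is nondecreasing, $K$-Lipschitz and zero at $0$. Let $\zeta\ge0$ be an $\mathcal F_{t_0}$-measurable random measure with $E\zeta(w)<\infty$. Let $B\ge0$ be predictable, with $\mathbf EB_s$ integrable on bounded intervals. Put $J_t=P_{t-t_0}\zeta+\int_{t_0}^tP_{t-s}B_s\,ds$. Then*
$$U=J+f(U)\star L^\varepsilon$$
*has a unique nonnegative predictable solution with $\mathbf EU_t$ locally bounded. It is nondecreasing in $(\zeta,B)$, and $E[U_t\mid\mathcal F_{t_0}]=E[J_t\mid\mathcal F_{t_0}]$.*

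*Proof.* Take $t_0=0$. Put $c=Kc_\varepsilon$ and $S_t=e^{-ct}P_t$, and define
$$\Phi(U)_t=S_t\zeta+\int_0^tS_{t-s}\big[B_s+cU_s-c_\varepsilon f(U_s)\big]ds+\int_{(0,t)\times\mathbb R^d}e^{-c(t-s)}p_{t-s}(\cdot-z)f(U_s(z))\,\Lambda(ds,dz).$$
Both $f(v)$ and $cv-c_\varepsilon f(v)$ are nonnegative and nondecreasing. So $\Phi$ is an order-preserving map on nonnegative predictable fields. By the compensation formula,
$$E\Phi(U)_t=S_tE\zeta+\int_0^tS_{t-s}[EB_s+cEU_s]\,ds .$$
The identity $P_t=S_t+c\int_0^tS_{t-s}P_s\,ds$ shows that $EJ$ is a fixed point of this linear recursion.

Hence the iterates $\Phi^n(0)$ increase and have means at most $EJ$. By monotone convergence their limit $U$ satisfies $U=\Phi(U)$. The same identity removes the damping and gives the stated equation.

Monotonicity in the data holds for each iterate, and the formula for the mean follows by compensation. Uniqueness follows from Gronwall's lemma and
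$$\mathbf E|(H\star L^\varepsilon)_t|\le Cc_\varepsilon\int_0^t\mathbf E|H_s|\,ds. \tag{8}$$
∎

## 3. Proof of Theorem 1

Put $u=X-Y$, $D=\sigma(X)-\sigma(Y)$ and $B=b(X)-b(Y)$. Since $\sigma$ is nondecreasing, the positive and negative parts satisfy $D^\pm\le c_\sigma(u^\pm)^\gamma$. Steps 1 and 2 below hold for every $\gamma\in(0,1)$.

**Step 1: the splitting.** Fix an interval $[t_0,t_0+h]$ with $h\le1$, and a level $\delta>0$. Put $K=2c_\sigma\delta^{\gamma-1}$. Lemma 5 gives nonnegative fields
$$U^1_t=P_{t-t_0}u_{t_0}^++\int_{t_0}^tP_{t-s}B_s^+ds+\big((D^+\wedge KU^1)\star L^\varepsilon\big)_t,$$
$$U^2_t=P_{t-t_0}u_{t_0}^-+\int_{t_0}^tP_{t-s}B_s^-ds+\big((D^-\wedge KU^2)\star L^\varepsilon\big)_t,$$
where $u_0=\mu-\mu'$. The remainder $R=u-U^1+U^2$ satisfies
$$R=H\star L^\varepsilon+D\star L_\varepsilon,\qquad H=(D^+-KU^1)^+-(D^--KU^2)^+. \tag{9}$$
Because $U^1,U^2\ge0$, we have $|H|\le|D|$ and
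$$u^+\le U^1+|R|,\qquad u^-\le U^2+|R|. \tag{10}$$

The key observation is that
$$H\ne0\ \text{ and }\ |D|\le K|u|/2\quad\Longrightarrow\quad|u|\le2|R|. \tag{11}$$
Indeed, if $H>0$, then $u>0$ and $KU^1<D\le Ku/2$, so (10) gives $u\le2|R|$. The case $H<0$ is symmetric.

The inequality $|D|\le K|u|/2$ holds whenever $|u|>\delta$. Therefore
$$|H|^\alpha\le C(\delta+|R|)^\rho\,\mathbf 1\{0<|u|\le\delta\vee2|R|\}. \tag{12}$$

**Step 2: the remainder has size $h^\kappa$.** Choose $\delta=h^\kappa$, so that $\delta^{\alpha-\rho}=h^{1-a}$. Put $e(t)=\limsup_{\varepsilon\to0}\|R_t\|_q^\alpha$.

By (3), $\mathbf E|H_s|^\alpha\le\mathbf E|D_s|^\alpha\le Cs^{-a}$, uniformly in $\varepsilon$. So $e(t)\le Ct^{1-2a}$ is integrable, and the reverse Fatou lemma applies in (6). Together with (12) this gives
$$e(t)\le C\int_{t_0}^t(t-s)^{-a}\big(\delta^\rho+e(s)^\gamma\big)ds .$$
The function $\tilde e(v)=\delta^{-\alpha}e(t_0+hv)$ therefore satisfies
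$$\tilde e(v)\le C\int_0^v(v-v')^{-a}(1+\tilde e(v'))\,dv',\qquad 0<v\le1.$$
The singular Gronwall lemma [He, Lemma 7.1.1] gives
$$e(t)\le C\delta^\alpha\qquad(t_0<t\le t_0+h), \tag{13}$$
with $C$ independent of $t_0$ and $h$.

**Step 3: summing the remainders.** Define
$$\eta_h(s)=\big(\mathbf P(0<|u_s|\le\sqrt\delta)+\sqrt\delta\,\big)^{1-\rho/q}.$$
This function is bounded and tends to $0$ pointwise as $h\to0$. The event in (12) has measure at most $\mathbf P(0<|u_s|\le\sqrt\delta)+2\delta^{-1/2}\mathbf E|R_s|$. By Hölder's inequality and (13),
$$\limsup_{\varepsilon\to0}\mathbf E|H_s|^\alpha\le C\delta^\rho\eta_h(s).$$

Fix $t>0$, and let $h=t/n$ and $t_j=jh$. Let $e_j$ be the value $e(t_{j+1})$ for the interval $[t_j,t_{j+1}]$. For a fixed $k>1/(1-a)$, (6) and Hölder's inequality give
$$e_j\le C\delta^\rho\int_{t_j}^{t_{j+1}}(t_{j+1}-s)^{-a}\eta_h(s)\,ds\le C\delta^\alpha\Big(\frac1h\int_{t_j}^{t_{j+1}}\eta_h^k\Big)^{1/k}.$$
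Now we use $\gamma\ge\gamma_c$, which means $\delta\le h$. By concavity,
$$\sum_{j<n}e_j^{1/\alpha}\le Ct\Big(\frac1t\int_0^t\eta_h^k\Big)^{1/(k\alpha)}\longrightarrow0. \tag{14}$$

**Step 4: conclusion.** By (10) and the formula for the means of $U^1$ and $U^2$,
$$e^{-t_{j+1}/2}\mathbf E|u_{t_{j+1}}|\le e^{-t_j/2}\mathbf E|u_{t_j}|+\int_{t_j}^{t_{j+1}}e^{-s/2}\mathbf E|B_s|\,ds+2e_j^{1/\alpha},$$
where $\mathbf E|u_0|$ means $|\mu-\mu'|(w)$. Sum over $j$ and apply (14). Since $|B|\le(\mathrm{Lip}\,b)|u|$, Gronwall's lemma completes the proof. ∎

## 4. Proof of Theorem 2

We feed the immigration to $X$ and $Y$ in rapid alternation, and show that the two solutions stay apart.

Call $(f,\varepsilon)$ a *$k$-approximation* if $\varepsilon\le1/k$ and $f$ is a bounded, nondecreasing, Lipschitz function with $0\le f(v)\le v^\gamma$, with equality on $[1/k,k]$. For a bounded deterministic rate $\iota(t)\ge0$, Lemma 5 gives a nonnegative solution of
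$$X_t=\int_0^t\iota(s)\,ds+(f(X)\star L^\varepsilon)_t. \tag{15}$$
The construction commutes with spatial shifts, so these solutions are jointly stationary in $x$.

Their $q$-th moments are finite because $f$ is bounded. By (6), $\|X_t\|_q^\alpha\le C+C\int_0^t(t-s)^{-a}\|X_s\|_q^\rho\,ds$. Since $\rho<\alpha$, for every $q<\alpha$ and $T'<\infty$,
$$\sup_{t\le T',\,x}EX_t(x)^q\le C. \tag{16}$$
The constant does not depend on $(f,\varepsilon)$, and depends on $\iota$ only through an upper bound.

### 4.1. Weak immigration produces a sparse solution

**Lemma 6.** *There are $c,C>0$ with the following property. For each $\eta\in(0,1]$ there is $k(\eta)$ such that, for every $k(\eta)$-approximation and every rate $0\le\iota\le\eta$,*
$$E[\eta\wedge P_1X_1(0)]\le C\eta^{1+c}.$$

*Proof.* Let $\ell=\eta^{1-c}$, where $c\in(0,1)$ is chosen below. For $t\le1$ put $\phi_t=\ell^{-1}P_{1-t}(w^{1/\alpha})$, which is comparable to $\ell^{-1}w^{1/\alpha}$. Then
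$$M_t:=X_t(\phi_t)+\int_t^1\!\!\int\iota(s)\phi_s\,dz\,ds=M_0+\int_0^t\!\!\int\phi f(X)\,dL^\varepsilon$$
is a nonnegative martingale with $M_0\le C\eta^c$. Define
$$\psi_\varepsilon(y)=\int_\varepsilon^\infty(e^{-ry}-1+ry)\,\nu(dr),\qquad \Gamma_t=\int_0^t\!\!\int\psi_\varepsilon(\phi f(X))\,dz\,ds .$$
By Itô's formula, $e^{-M_t-\Gamma_t}$ is a local martingale, and it is bounded. Hence $E(1-e^{-\Gamma_1})\le M_0$.

For small $\vartheta>0$ we have $0\le y^\alpha-\psi_\varepsilon(y)\le C\varepsilon^\vartheta y^{\alpha+\vartheta}$. Put $\Gamma^*=\int_0^1\!\int\phi^\alpha X^\rho$. By (16), $E(\Gamma^*-\Gamma_1)\to0$ as $k\to\infty$, uniformly over $k$-approximations and rates. For large $k$ we thus have $E(1-e^{-\Gamma^*})\le C\eta^c$. Consequently the stopping time
$$\tau=\inf\Big\{t:\int_0^t\!\!\int X^\rho w\,dz\,ds\ge\ell^\alpha\Big\}$$
satisfies $P(\tau\le1)\le C\eta^c$.

Let $\mathbf Q$ be the sub-probability measure $\mathbf 1_{\{\tau>1\}}P\otimes dt\otimes w\,dx$, with $t\in[0,1]$. By the definition of $\tau$, $\int X^\rho d\mathbf Q\le\ell^\alpha$.

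On $\{\tau>1\}$ we may replace $f(X)$ in (15) by $f(X)\mathbf 1_{(0,\tau]}$. Integrating the tail bound in (6) over $t\in[0,1]$, and using $\eta\le\ell$, gives $\int X^qd\mathbf Q\le C\ell^q$.

If $\rho\ge1$, Jensen's inequality gives $\int X\,d\mathbf Q\le\ell^{\alpha/\rho}$. If $\rho<1$, write $1=\xi\rho+(1-\xi)q$, and Hölder's inequality gives $\int X\,d\mathbf Q\le C\ell^{1+\xi(\alpha-\rho)}$. In both cases the exponent of $\ell$ exceeds $1$ and does not depend on $c$. So we can fix $c$ small enough that $\int X\,d\mathbf Q\le C\eta^{1+2c}$.

There is therefore a time $r\in[1-\eta^c,1]$ with $E[X_r(w);\tau>1]\le C\eta^{1+c}$. Also $E[X_1(w)\mid\mathcal F_r]\le CX_r(w)+\eta^{1+c}$. By the conditional Jensen inequality,
$$E[\eta\wedge X_1(w)]\le\eta P(\tau\le1)+CE[X_r(w);\tau>1]+\eta^{1+c}\le C\eta^{1+c}.$$
Since $p_1\le Cw$, the lemma follows. ∎

Now suppose $\iota\le2\theta$. By the scaling of the stable noise, the field $s^{-\kappa}X_{st}(\sqrt s\,x)$ solves an equation of the form (15). Its coefficient is $s^{-\kappa\gamma}f(s^\kappa v)$, its cutoff is $\varepsilon s^{-(1+d/2)/\alpha}$, and its rate is at most $\eta=2\theta s^{1-\kappa}$.

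Since $\gamma<\gamma_c$, we have $\kappa<1$, so $\eta$ is small for small $s$. Put $c_1=c(1-\kappa)/2$. For all small $s$, and for $k$ large depending on $s$, Lemma 6 gives
$$E[s\wedge P_sX_s(x)]\le Cs^{1+2c_1}. \tag{17}$$

### 4.2. A doubling inequality

Let $T$ be a small power of $1/2$, and let $h=2^{-n}T$. Let $\iota=2\theta$ on the intervals $[2jh,(2j+1)h)$, and $\iota=0$ elsewhere. Let $X$ and $Y$ solve (15) with rates $\iota$ and $2\theta-\iota$, using the same noise and the same $k$-approximation.

Choose $k\ge n$ so large that (17) holds for both fields at every $s\in\{h,2h,4h,\dots,T/2\}$. Fix such an $s$ and put
$$u=X-Y,\qquad m(t)=\mathbf E|u_t|,\qquad Q=P_s(X_s+Y_s),\qquad G=P_su_s^+\wedge P_su_s^-.$$

**The two signs overlap little.** Let $D=f(X)-f(Y)$, and let $K$ be the Lipschitz constant of $f$. Construct $U^1,U^2$ as in Step 1 of §3, from time $0$, with sources $\iota$ and $2\theta-\iota$ in place of $B^+$ and $B^-$.

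Then $R=H\star L^\varepsilon$. From $D^\pm\le Ku^\pm$ and (10) we get $|H|\le K|R|$. By (8) and Gronwall's lemma, $R=0$. Hence $u^+\le U^1$ and $u^-\le U^2$.

For $r\le s$, consider the nonnegative martingales $M^i_r=E[P_sU^i_s(x)\mid\mathcal F_r]$. Their initial values are constants with sum $2\theta s$. Their increments are integrals against $L^\varepsilon$, with integrands supported on $\{D>0\}$ and $\{D<0\}$ respectively.

So $M^1$ and $M^2$ have no common jumps, and $M^1M^2$ is a nonnegative local martingale. It follows that
$$EG(x)^2\le E[M_s^1M_s^2]\le\theta^2s^2 .$$
Since $G\le Q$, we have $G\le A(s\wedge Q)+G^2/(As)$ for every $A\ge1$. Taking $A=s^{-c_1}$ and using (17),
$$\mathbf EG\le Cs^{1+c_1}. \tag{18}$$

**Old and new differences overlap little.** Let $X',Y'$ solve the same equations as $X,Y$, but started from zero at time $s$. This pair is independent of $\mathcal F_s$. After a time shift it has the law of $(X,Y)$ or of $(Y,X)$. By Lemma 5, $X\ge X'$ and $Y\ge Y'$.

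Write $u_{2s}=u'+W$, where
$$u'=X'_{2s}-Y'_{2s},\qquad W=(X_{2s}-X'_{2s})-(Y_{2s}-Y'_{2s}).$$
Then $\mathbf E|u'|=m(s)$, and
$$E[W\mid\mathcal F_s]=P_su_s,\qquad E[|W|\mid\mathcal F_s]\le Q,\qquad E[|u'|\mid\mathcal F_s]\le2\theta s .$$
By stationarity, $\mathbf E|W|\ge\mathbf E|P_su_s|=m(s)-2\mathbf EG$. Also $\mathbf E(|u'|\wedge|W|)\le\mathbf E(2\theta s\wedge Q)$. Now use
$$|u'+W|\ge|u'|+|W|-2(|u'|\wedge|W|)$$
together with (17) and (18). We obtain
$$m(2s)\ge2m(s)-Cs^{1+c_1}.$$

At the first scale, $m(h)\ge|\mathbf Eu_h|=2\theta h$. Dividing by $2s$ and summing over the scales gives $m(T)/T\ge2\theta-CT^{c_1}$. We fix $T$ so small that
$$m(T)\ge\theta T\qquad\text{for every }n. \tag{19}$$

### 4.3. Passing to the limit

Denote the pair just constructed by $(X^n,Y^n)$, and its approximation by $(f_n,\varepsilon_n)$. Both integrated rates tend uniformly to $\theta t$.

Put $g_{t,x}(s,z)=p_{t-s}(x-z)\mathbf 1_{0<s<t}$. Since $a<1$, the map $(t,x)\mapsto g_{t,x}\in L^\alpha(ds\,dz)$ is uniformly continuous for bounded $t$. By (5) and (16), the fields $X^n,Y^n$ have a common modulus of continuity in $L^q(P)$ on bounded time intervals.

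Consider the values of $X^n,Y^n$ at dyadic points, together with the values of $N$ and $L$ on bounded dyadic boxes (bounded away from $r=0$ in the case of $N$). This countable family is tight, so it converges in law along a subsequence. The limit consists of a Poisson measure $N$, its stable noise $L$, and nonnegative variables $X,Y$ indexed by dyadic points.

Independence of the future noise from the past passes to the limit. So $N$ is Poisson in the usual augmentation of the filtration that these variables generate.

Let $X^{(j)}$ be the predictable step field that takes, on each dyadic cell of order $j$ (open on the left in time), the value of $X$ at the lower corner. By the common modulus, a fast subsequence of $X^{(j)}$ converges, a.s. at each point, to a predictable $L^q$-continuous extension of $X$. Do the same for $Y$. The bound (16) persists.

Fix a dyadic $(t,x)$. Choose step functions $g_j\to g_{t,x}$ in $L^\alpha$, supported on finitely many cells of order $j$ before time $t$. By (16) and the common modulus,
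$$\lim_{j\to\infty}\limsup_{n\to\infty}E\iint\big|g_{t,x}f_n(X^n)-g_j\,(X^{n,(j)})^\gamma\big|^\alpha=0 .$$
On each cell, $L^{\varepsilon_n}-L\to0$ in probability. By (5), the variable
$$X^n_t(x)-\theta t-\int g_j\,(X^{n,(j)})^\gamma\,dL$$
therefore tends to $0$ in probability as $n\to\infty$ and then $j\to\infty$.

This variable is a fixed continuous function of finitely many members of our countable family. Let $n\to\infty$, and then let $j\to\infty$ using (5). We get
$$X_t(x)=\theta t+(X^\gamma\star L)_t(x).$$
By $L^q$-continuity this holds for all $(t,x)$. The same argument applies to $Y$, with the same $L$. Finally, (19), stationarity and uniform integrability give $E|X_T(x)-Y_T(x)|\ge\theta T$. ∎

## 5. Proof of Theorem 3

Now $\gamma=1/\alpha$ and $\rho=1$. The gain over Theorem 1 comes from the fact that $v^\gamma$ is Lipschitz away from $0$. The remainder is then generated only where the solutions themselves are small but not both zero.

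### 5.1. Standard facts

Let $V_t\phi$ solve $\partial_tV=\frac12\Delta V-V^\alpha$ with initial value $\phi\ge0$. It is monotone in $\phi$, and $V_t\phi\le P_t\phi\wedge(\beta t)^{-1/\beta}$.

A finite-mass solution solves the martingale problem of super-Brownian motion in its filtration [My, Theorem 1.6]. Thus
$$E[X_{t+r}(\phi)\mid\mathcal F_t]=X_t(P_r\phi),\qquad E[e^{-X_{t+r}(\phi)}\mid\mathcal F_t]=e^{-X_t(V_r\phi)}. \tag{20}$$

Since $d\beta<2$, there is a unique solution $V^c$ with initial value $c\delta_0$ [BF]. As $c\uparrow\infty$, $V_1^c\uparrow F$ [KP]. The function $t^{-1/\beta}F(x/\sqrt t)$ solves the same equation. The profile $F$ is positive, smooth and radial, with $F(y)\sim A|y|^{2\kappa}e^{-|y|^2/2}$ at infinity for some $A>0$ [BPT].

Write $\mathcal L=\frac12\Delta-\frac12y\cdot\nabla$. Then $\lambda_0$ is the bottom of the spectrum of $-\mathcal L+\alpha F^\beta$ in $L^2(p_1dy)$.

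Fix $\vartheta\in(1/2,1/\alpha)$ and an integer $n\ge2$ with $2\vartheta n>n+3$.

**Lemma 7.** *For $c>0$ and $\lambda<\lambda_0$ there is $C$ such that, for all $v>0$ and $t\ge1$,*
$$\int\big[V_t(cp_{n-1}+vp_{n+2})-V_t(cp_{n-1})\big]dx\le C\min(v,v^\vartheta)\,t^{-\lambda}.$$

*Proof.* Call the integrand $\omega_t\ge0$, and put $t'=t+n-1$. By comparison, $V_t(cp_{n-1})\ge V^c_{t'}$. Convexity then gives
$$\partial_t\omega\le\tfrac12\Delta\omega-\alpha(V^c_{t'})^\beta\omega .$$
Also $\omega_1\le\min(vp_{n+3},C)\le C\min(v,v^\vartheta)p_{n+3}^\vartheta$.

Write $\omega_t(x)=p_{t'}(x)\varphi_\tau(x/\sqrt{t'})$ with $\tau=\log t'$. By scaling,
$$\partial_\tau\varphi\le\mathcal L\varphi-\alpha F_\tau^\beta\varphi,\qquad F_\tau=V_1^{c\exp(\kappa\tau)} .$$
By the choice of $n$, the norm of $\varphi_{\log n}$ in $L^2(p_1dy)$ is at most $C\min(v,v^\vartheta)$.

By Dini's theorem, $F_\tau^\beta\uparrow F^\beta$ uniformly. So for some $\tau_0$, the spectrum of $-\mathcal L+\alpha F_{\tau_0}^\beta$ lies in $[\lambda,\infty)$. By the Feynman–Kac formula, $\varphi$ is dominated by the evolution under $\mathcal L$ up to time $\tau_0$, and under $\mathcal L-\alpha F_{\tau_0}^\beta$ afterwards. Hence
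$$\int\omega_t\,dx=\int\varphi_\tau p_1\,dy\le\|\varphi_\tau\|_{L^2(p_1dy)}\le C\min(v,v^\vartheta)e^{-\lambda\tau}.\qquad∎$$

### 5.2. Uniqueness when $\lambda_0>1$

Let $X,Y$ be finite-mass solutions with the same noise and the same initial measure $\mu$. Fix $1<\lambda'<\lambda<\min(\lambda_0,2)$ and $0<t_*<t$.

Divide $[t_*,t]$ into intervals $[t_j,t_{j+1}]$ of small length $h$. Define $s$ by $h=s^{\lambda'}$, and put $\delta=s^\kappa$, so that $\delta^\beta=s^{1-a}$. On $[t_j,t_{j+1}]$ we use the splitting from Step 1 of §3 with this $\delta$. Let $\mathcal G=\mathcal F_{t_j-ns}$.

**Step 1: a better bound on $H$.** We have $|D|^\alpha\le|u|$ and $|D|\le(X\vee Y)^{\gamma-1}|u|$. So (11) applies whenever $X\vee Y>\delta$. This gives
$$|H|^\alpha\le X\mathbf 1_{X\le\delta}+Y\mathbf 1_{Y\le\delta}+C\chi(|R|),\qquad\chi(v)=\min(\delta^{-\beta}v^\alpha,v). \tag{21}$$

Let $\zeta=X_{t_j-ns}$ and $r\in[t_j,t_{j+1}]$, and put $\tau=r-t_j+ns\in[ns,(n+1)s]$. For $\phi=\delta^{-1}p_\eta(x-\cdot)$ we have $(V_v\phi)^\beta\le C\delta^{-\beta}v^{-a}$. The Feynman–Kac formula then gives $V_\tau\phi\ge cP_\tau\phi$.

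Let $\eta\to0$ in (20). With $A=P_\tau\zeta(x)/\delta$, for a.e. $x$ we get
$$E[X_r(x)\mathbf 1_{X_r(x)\le\delta}\mid\mathcal G]\le\delta\min(A,e^{1-cA})\le C\delta Ae^{-cA}\le C\delta\,\Xi_X(x),$$
where, after decreasing $c$,
$$\Xi_X=\delta^{-1}P_{(n+1)s}\zeta\cdot\exp(-cP_{ns}\zeta/\delta).$$
Define $\Xi_Y$ in the same way.

**Step 2: a local estimate of the remainder.** For $y\in\mathbb R^d$, put $w_y(x)=s^{-d/2}w((x-y)/\sqrt s)$. Then $P_rw_y\le Cw_y$ for $r\le s$. Let $\mathbf E_y$ denote conditional expectation given $\mathcal G$, followed by integration against $w_y$. Lemma 4 holds for $\mathbf E_y$. Put
$$z_y=\int(\Xi_X+\Xi_Y)w_y\,dx,\qquad \Theta=\sup_{t_j<r\le t_{j+1}}\limsup_{\varepsilon\to0}\int_{t_j}^r(r-v)^{-a}\,\mathbf E_y|H_v|^\alpha dv .$$
The variable $\Theta$ is finite, because $|H|^\alpha\le X+Y$ has bounded conditional mean.

Integrate the tail bound (6) against $\chi'$ over $(\delta s^2,\delta)$ and over $(\delta,\infty)$. Since $\chi(\delta s^2)=\delta s^{2\alpha}$, we get
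$$\limsup_{\varepsilon\to0}\mathbf E_y\chi(|R_r|)\le C\delta s^{2\alpha}+C\delta^{-\beta}\log(1/s)\,\Theta .$$
The term $D\star L_\varepsilon$ in (9) disappears here because $\chi(v+v')\le C\chi(v)+Cv'$. By (21) and the reverse Fatou lemma,
$$\Theta\le Ch^{1-a}\delta(z_y+s^{2\alpha})+C(h/s)^{1-a}\log(1/s)\,\Theta .$$
For small $s$ the last term can be absorbed, so $\Theta\le C\delta^\alpha(z_y+s^{2\alpha})$. By (6) and (10),
$$\mathbf E_y|u_{t_{j+1}}|\le\mathbf E_yP_h|u_{t_j}|+C\delta\big(z_y^{1/\alpha}+s^2\big). \tag{22}$$

**Step 3: the expected error.** We claim that, uniformly in $j$,
$$\delta\,E\int z_y^{1/\alpha}dy\le C(t_*)\,s^\lambda. \tag{23}$$

Partition $\mathbb R^d$ into cubes $I$ of side $\sqrt s$. Comparing Gaussian kernels gives $\sup_I\Xi_X^{1/\alpha}\le C\inf_I\Xi'$, where
$$\Xi'=(P_{(n+2)s}\zeta/\delta)^{1/\alpha}\exp(-c'P_{(n-1)s}\zeta/\delta)$$
for some $c'>0$. Also $\int(\int_Iw_y)^{1/\alpha}dy=C|I|$. By subadditivity of $v^{1/\alpha}$,
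$$\int\Big(\int\Xi_Xw_y\,dx\Big)^{1/\alpha}dy\le C\int\Xi'dx .$$

Now use $A^{1/\alpha}=C\int_0^\infty(1-e^{-vA})v^{-1-1/\alpha}dv$, the Laplace formula (20), and the scaling relation $\delta^{-1}p_{ks}(x)=s^{-1/\beta}p_k(x/\sqrt s)$. With $T_j=t_j/s-n$, this yields
$$E\int\Xi'dx\le\frac{C\mu(1)}\delta\int_0^\infty\!\!\int\big[V_{T_j}(c'p_{n-1}+vp_{n+2})-V_{T_j}(c'p_{n-1})\big]dx\,\frac{dv}{v^{1+1/\alpha}} .$$
By Lemma 7 and $\vartheta<1/\alpha<1$, the right side is at most $C\delta^{-1}T_j^{-\lambda}$. For small $s$, $T_j\ge t_*/(2s)$. The same bound holds for $Y$, which proves (23).

**Step 4: conclusion.** For small $s$, the weight $\tilde w=\int w_y\,w(y)\,dy$ is comparable to $w$, uniformly in $s$. It satisfies $P_h\tilde w\le e^{h/2}\tilde w$.

Take expectations in (22), integrate against $w(y)dy$, and iterate over $j$. By (23), the total error is at most $C(t_*)s^\lambda/h=C(t_*)s^{\lambda-\lambda'}$, which tends to $0$. Therefore
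$$\mathbf E|u_t|\le Ce^{t/2}\,\mathbf E|u_{t_*}|,$$
with $C$ independent of $t_*$.

Finally, apply (13) on $[0,t_*]$, where $U^1=U^2=0$ and $R=u$. It gives $\mathbf E|u_{t_*}|\le Ct_*^\kappa$. Letting $t_*\to0$ shows that $u_t=0$. By right-continuity, the two measure-valued processes are indistinguishable.

### 5.3. Proof of the bound (4)

The function $\varphi=F/p_1$ satisfies $\mathcal L\varphi=(F^\beta-\kappa)\varphi$. Let $g(r)$ be the radial derivative of $\log\varphi$, and write $Z=F^\beta$. Then $g(0)=0$, $Z'=\beta Z(g-r)$, and
$$g'+\frac{d-1}rg+g^2-rg=2(Z-\kappa). \tag{24}$$
Differentiating, at any point $r>0$ with $g'(r)=0$ we have
$$g''=\Big(1+\frac{d-1}{r^2}\Big)g-2\beta Z(r-g).$$
This rules out a negative local minimum of $g$. At a positive local maximum, multiply by $g$ and use (24):
$$\Big(1+\frac{d-1}{r^2}\Big)g^2\le2\beta Z\,g(r-g)=4\beta Z(\kappa-Z)+2(d-1)\beta Z\,\frac gr .$$
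Since $2\beta Zg/r-g^2/r^2\le\beta^2Z^2$, it follows that
$$g^2\le4\beta Z(\kappa-Z)+(d-1)\beta^2Z^2\le\frac{4\beta\kappa^2}{4-(d-1)\beta}. \tag{25}$$

The asymptotics of $F$ and the mean value theorem give points $r_i\to\infty$ with $g(r_i)\to0$. Considering the extrema of $g$ on $[0,r_i]$, we see that the final bound in (25) holds everywhere.

The positive function $\varphi^\alpha$ satisfies
$$(-\mathcal L+\alpha F^\beta)\varphi^\alpha=\big(\alpha\kappa-\tfrac12\alpha\beta g^2\big)\varphi^\alpha .$$
For $\psi>0$ and $f\in C_c^\infty$, integration by parts gives
$$\int\tfrac12|\nabla f|^2p_1\ge\int\frac{-\mathcal L\psi}{\psi}\,f^2p_1 .$$
Taking $\psi=\varphi^\alpha$ yields $\lambda_0\ge\alpha\kappa-\frac12\alpha\beta\sup g^2$. With (25), this is (4).

At $\beta=2/(d+2)$, the right side of (4) equals $(1+\beta)\big(1-\frac{2\beta^2}{2+3\beta}\big)>1$. By continuity it exceeds $1$ for slightly larger $\beta$, and smaller $\beta$ are covered by Theorem 1.

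For $d=1$, the right side of (4) is
$$\Big(\frac1\beta+\frac12-\frac\beta2\Big)\Big(1-\frac\beta2+\frac{\beta^2}4\Big).$$
Both factors are positive and decreasing on $(0,1)$, and at $\beta=4/5$ the product is $1.026$. This completes the proof of Theorem 3. ∎
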